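\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hypo}[thm]{Hypothesis}
\newenvironment{prf}{{\sc Proof.}}{\hfill $\diamond$\medskip}
\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}\def\SO{\mathrm{SO}}
\def\Aut{\mathrm{Aut}}\def\Out{\mathrm{Out}}
\def\End{\mathrm{End}}\def\Hom{\mathrm{Hom}}
\def\F{\mathbb{F}}\def\cS{\mathcal{S}}\def\fA{\mathfrak{A}}\def\ft{\mathfrak{t}}
\def\bX{\mathbf{X}}\def\bD{\mathbf{D}}\def\bG{\mathbf{G}}\def\bT{\mathbf{T}}

\begin{document}

\title[Maximal subgroups in polynomial time]{The maximal subgroups of the finite classical groups can be determined in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal subgroups of a finite classical group are known, except for those in Aschbacher's class $\cS$, which come from irreducible modules of quasisimple groups. These have been determined only in small dimensions. We prove that they can be determined in every dimension $n$ and over every field $\F_q$, by a Las Vegas algorithm whose running time is polynomial in $n$ and $\log q$. The result holds for all almost simple classical groups.

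The algorithm constructs the relevant modules and then decides which of them give maximal subgroups. It requires neither a character formula nor a classification of the imprimitive modules, irreducible tensor products or irreducible restrictions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives an algorithmic solution of the maximal subgroup problem for the finite classical groups. Let $X$ be an almost simple group whose socle $X_0$ is a classical group of dimension $n$ over $\F_q$. By Aschbacher's theorem \cite{Asch}, a maximal subgroup of $X$ not containing $X_0$ belongs to one of eight geometric families or to a class $\cS$. In the latter case it is the normalizer of a non-abelian simple subgroup $S<X_0$ with the following properties:
\begin{enumerate}
\item a covering group of $S$ is absolutely irreducible on the natural module;
\item this representation cannot be written over a proper subfield;
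\item it preserves no forms other than those preserved by $X_0$.
\end{enumerate}
The geometric maximal subgroups were classified by Kleidman and Liebeck \cite{KL} for $n\ge13$. Holt and Roney-Dougal \cite{HR1,HR2} have shown how to construct them in polynomial time. For $\cS$ there are two questions. Which groups $S$ occur, and when is $N_X(S)$ maximal?

Bray, Holt and Roney-Dougal \cite{BHR} answered both for $n\le12$, and the dimensions $13$ to $17$ are treated in the theses of Schr\"oder \cite{Schr} and Rogers \cite{Rog}. The tables of Hiss and Malle \cite{HiMa} and of L\"ubeck \cite{Lue} answer the first question up to dimension $250$. In general not even the degrees of the modular irreducible representations are known, and the determination of $\cS$ is regarded as intractable; see the recent paper of Burness and Wang \cite{BW}.

The second question has been attacked one type of overgroup at a time. Imprimitive overgroups are the subject of the memoir of Hiss, Husen and Magaard \cite{HHM}, which is our starting point, and of its continuations \cite{HM,Klu}. For tensor products see Magaard and Tiep \cite{MT}. For overgroups of Lie type see Seitz \cite{Sei87,Sei90}, Testerman \cite{Tes}, and Magaard, R\"ohrle and Testerman \cite{MRT}. For alternating overgroups see Kleshchev, Morotti and Tiep \cite{KMT}. These results aim at explicit lists of exceptions, and together they do not yet give a complete one.

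Our main theorem answers both questions, with no restriction on $n$ or $q$ beyond the range of \cite{BHR}.

\begin{thm}\label{Main}
There is a Las Vegas algorithm with the following properties.

Its input is an almost simple classical group $X$ of dimension $n\ge13$ over $\F_q$, given by the type of $X_0$, a model of the field, and generators of $X/X_0$.

Its output is one representative of each conjugacy class of maximal subgroups of $X$ belonging to $\cS$. Each is given by generators, together with the isomorphism type of its socle.

The output is always correct, and the expected running time is bounded by a polynomial in $n$ and $\log q$.
\end{thm}

Together with the tables of \cite{KL} and \cite{BHR}, this determines all maximal subgroups of $X$ that do not contain $X_0$. The bound is polynomial in $\log|X|$, so that in general neither the elements of $X$ nor those of $S$ can be listed, nor can the vectors of the natural module.

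We should say what the theorem does not give. It is not a list in closed form. The degree of the polynomial is very large, and we make no claim that the algorithm is practical. The proof depends on the classification of the finite simple groups.

The part of the algorithm that answers the first question can be stated separately.

\begin{thm}\label{Tables}
Given $n$ and a prime $p$, one can construct the following in Las Vegas time polynomial in $n$ and $\log p$.

{\rm (a)} All non-trivial irreducible projective representations of degree at most $n$ over $\bar\F_p$ of all non-abelian finite simple groups that are not of Lie type in characteristic $p$.

{\rm (b)} All non-trivial restricted irreducible representations of degree at most $n$ of all simply connected simple algebraic groups over $\bar\F_p$.
\end{thm}

Here is how the proof is arranged. Section~\ref{Gen} fixes the notation and contains some general lemmas. In Section~\ref{Mod} we prove Theorem~\ref{Tables} and obtain a list of candidates for $S$. The essential input is the polynomial bound on representation growth due to Guralnick, Larsen and Tiep \cite{GLT}. They used it to bound the number of classes of maximal subgroups.

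The main difficulty is to decide maximality. One cannot run through all embeddings of $S$ in the other candidates $T$; for example, $S$ can have too many permutation representations of degree $n$. We get around this by looking only for a \emph{minimal} overgroup $Y$ of $N_X(S)$. In Section~\ref{Red} we divide such overgroups into four kinds, by a Clifford-theoretic argument modelled on Aschbacher's. Three kinds are treated in Section~\ref{Geo}. In the fourth, $Y$ is almost simple and $N_X(S)$ is one of its maximal subgroups. This leaves only polynomially many embeddings of $S$ in the socle of $Y$, which we construct in Section~\ref{AS}. The proof is completed in Section~\ref{End}.

\section{Generalities}\label{Gen}

Throughout, $q=p^f$ for a prime $p$, and $K$ is an algebraic closure of $\F_p$. We assume $n\ge13$ and put $V=K^n$ and $M=\End(V)$.

\subsection{Notation}\label{Not}
A subgroup of $\PGL(V)$ is called irreducible if its inverse image in $\GL(V)$ is. By Schur's lemma, a perfect irreducible subgroup has trivial centralizer in $\PGL(V)$.

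Let $\varphi$ raise matrix entries to the $p$th power, and let $\gamma$ be the inverse transpose map. The elements of $\langle\varphi\rangle\times\langle\gamma\rangle$ are called \emph{types}, and $W^\tau$ denotes the twist of a module $W$ by a type $\tau$. Put
$$\fA=\PGL(V)\rtimes(\langle\varphi\rangle\times\langle\gamma\rangle).$$
This group acts on $M$ by semilinear automorphisms and anti-automorphisms, with $\gamma$ acting as transposition. The action commutes with passing from a subgroup of $\GL(V)$ to its linear span or its Lie algebra. If $S$ is simple and irreducible, then $C_\fA(S)$ maps isomorphically onto the group of types $\tau$ with $V^\tau\cong V$ as modules for the universal cover of $S$.

We write $X_0=O^{p'}(\bX^F)$. Here $\bX$ is the image in $\PGL(V)$ of $\SL(V)$, $\Sp(V)$ or the connected group $\SO(V)$, and $n$ is even in the last case if $p=2$. In the unitary case $F=\varphi^f\gamma$ and $\F=\F_{q^2}$. Otherwise $F=\varphi^f$ and $\F=\F_q$.

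Put $\Gamma=N_\fA(X_0)$ and $\Gamma_0=C_\fA(X_0)$. Then $\Gamma/\Gamma_0=\Aut(X_0)$ by \cite[\S2.1]{KL}. The group $\Gamma_0$ is central in $\Gamma$. It is generated by $F$ and, for symplectic and orthogonal groups, by the element $\delta$ that acts on $M$ as the adjoint map of the form. For $Y\le X$ we write $\hat Y$ for the inverse image of $Y$ in $\Gamma$.

A maximal subgroup of $X$ in class $\cS$ is a group $N$ as in the following hypothesis.

\begin{hypo}\label{H}
The group $S<X_0$ is non-abelian simple and irreducible, and $C_\fA(S)=\Gamma_0$. If $p=2$ and $X_0$ is symplectic, $S$ preserves no non-zero quadratic form. The group $N=N_X(S)$ satisfies $X=X_0N$.
\end{hypo}

Under this hypothesis $C_X(S)=1$, so $N$ is almost simple with socle $S$.

\begin{lem}\label{Normalize}
Assume Hypothesis~\ref{H}. If $N$ normalizes a subgroup $D<X_0$ with $D\not\le N$, then $N$ is not maximal in $X$.
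\end{lem}
\begin{prf}
Otherwise $X=DN$ normalizes $D$, although $1\ne D<X_0$.
\end{prf}

\subsection{Conventions on algorithms}
A quantity is \emph{polynomial} if it is bounded by a fixed polynomial in $n$ and $\log q$. It is \emph{bounded} if it is bounded by an absolute constant. The words \emph{compute} and \emph{decide} always refer to Las Vegas algorithms of polynomial expected running time. We use the following standard tools.

\begin{itemize}
\item[(A1)] We can construct finite fields of polynomial degree, factor polynomials, solve linear equations, and put forms into normal form. An object over $K$ is stored over such a field, and no step below combines more than a bounded number of these fields.
\item[(A2)] For modules given by matrices we can compute composition factors, endomorphism rings and spaces of homomorphisms \cite{Ron}. Hence we can find absolutely irreducible constituents and write them over their fields of definition.
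\item[(A3)] In a permutation group of polynomial degree we can compute orders, stabilizers and coset actions of polynomial degree. We can also test membership, and write elements as straight-line programs in the generators \cite{Ser}.
\item[(A4)] We can decide membership in $X_0$, using the form, the determinant, and the spinor norm or Dickson invariant. As $|\Out(X_0)|$ is polynomial, we can evaluate the map $\Gamma\to\Out(X_0)$.
\item[(A5)] Consider polynomial equations of bounded degree in a bounded number of unknowns. We can compute equations for the closure of a projection of the solution set, and a point on each irreducible component, over an extension of bounded degree. Indeed, linear algebra reduces to a bounded number of equations, and elimination theory then needs only a bounded number of field operations and factorizations \cite{Chi}.
\end{itemize}

\subsection{Connected overgroups}
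For a semisimple algebraic group $\bD$, let $\nu(\bD)$ be the number of positive roots.

\begin{lem}\label{Conn}
Assume Hypothesis~\ref{H}, and that $q>2$ or $|S|>6048$. Let $\bD\le\bX$ be closed, connected and $\hat N$-invariant, with $S\le\bD$ and $X_0\not\le\bD$. Put $D=O^{p'}(\bD^F)$. Then $S\le D$, with equality if and only if $|S|_p=q^{\nu(\bD)}$. If $S\ne D$, then $N$ is not maximal.
\end{lem}
\begin{prf}
Being irreducible, $\bD$ is semisimple with trivial center. Thus $D$ is a direct product of groups of Lie type, $\bD^F/D$ is abelian, and $|D|_p=q^{\nu(\bD)}$. In particular $S\le D$.

By Tits's lemma \cite[Theorem 2.6.7]{GLS}, a proper subgroup of $D$ containing a Sylow $p$-subgroup lies in a proper parabolic subgroup. Such a subgroup is reducible on $V$. This gives the criterion for equality.

If $N$ is maximal, then $D\le N$ by Lemma~\ref{Normalize}, so $D$ is almost simple with socle $S$. Hence $D=S$, unless $q=2$ and $D$ is $\Sp_4(2)$ or $G_2(2)$. These two cases are excluded.
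\end{prf}

\subsection{Tensor decompositions}
A \emph{tensor decomposition} is a set $\{A_1,\dots,A_k\}$ of $k\ge2$ pairwise commuting subalgebras $A_i\cong\End(V_i)$ that generate $M$, with $\dim V_i>1$.

\begin{lem}\label{TensInd}
An irreducible non-abelian simple group $S$ that permutes the members of a tensor decomposition normalizes each of them.
\end{lem}
\begin{prf}
Suppose that $A_1,\dots,A_l$ is an orbit with $l>1$, and put $a=\dim V_1$. Then $S$ is irreducible on $V_1\otimes\dots\otimes V_l$, so $|S|\ge a^{2l}\ge4^l$.

The group $S$ acts faithfully and primitively on some system of $m\le l$ blocks. A primitive group of degree $m$ not containing the alternating group has order less than $4^m$ \cite{PS}. So $S$ is alternating of degree $m$, and $m\ge10$. From $4^l\le m!$ we get $l/m<m-1$. The alternating group of degree $m-1$ has no proper subgroup of index less than $m-1$, so $l=m$.

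The stabilizer of $A_1$ cannot fix a line of $V_1$, since $S$ would fix the tensor product of its translates. Hence $a\ge m-3$ by \cite[Proposition 5.3.7]{KL}. This gives $a^{2l}>m!$, a contradiction.
\end{prf}

\begin{lem}\label{TensGroup}
Assume Hypothesis~\ref{H}, and let $\hat N$ stabilize a tensor decomposition. Let $\bD$ be $\prod_i\PGL(V_i)$ if $\bX=\PGL(V)$, and the connected centralizer of $\delta$ in this product otherwise. Then $S\le\bD\le\bX$ and $X_0\not\le\bD$. Every element of $\Gamma$ that stabilizes the decomposition normalizes $\bD$, and we can compute $\nu(\bD)$.
\end{lem}
\begin{prf}
By Lemma~\ref{TensInd}, the $V_i$ are irreducible modules for the universal cover of $S$. We have $X_0\not\le\bD$ because $X_0$ has no non-trivial projective representation over $K$ of degree less than $n$ \cite[Proposition 5.4.13]{KL}. The remaining assertions are clear if $\bX=\PGL(V)$.

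Otherwise $\delta$ fixes each $A_i$, since $V_j\cong V_i^*$ with $j\ne i$ would make $V$ reducible. So each $V_i$ carries an invariant non-degenerate symmetric or alternating form, which is alternating if $p=2$. The group $\bD$ is the product of the corresponding connected classical groups, and it contains the perfect group $S$. It preserves the product form and, if $p=2$, a quadratic form \cite[\S4.4]{KL}. As the forms invariant under $S$ are unique up to scalars, $\bD\le\bX$. Finally, $\nu(\bD)$ is determined by the dimensions and forms of the $V_i$.
\end{prf}

\section{The irreducible modules}\label{Mod}

Let $\mu(S)$ be the least degree of a faithful permutation representation of $S$. By the bounds in \cite[\S\S5.2, 5.3]{KL} there is an absolute constant $c$ with the following property. A non-abelian simple group with a non-trivial projective representation over $K$ of degree at most $n$ either satisfies $\mu(S)\le n^c$ or is of Lie type in characteristic $p$.

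Put $B=n^c$. We call a non-abelian simple group $S$ \emph{small} if $\mu(S)\le B$. We call it \emph{large} if it is not small, is of Lie type in characteristic $p$, and has order at most $|X_0|$. There are polynomially many groups of each kind, and every non-abelian simple subgroup of $X_0$ is small or large. Simple subgroups of small groups are small. By increasing $c$, we may assume that $B$, and hence the order of any large group, exceeds each of the absolute constants that occur below.

\subsection{Small groups}
A small group $S$ is of one of three kinds:
\begin{itemize}
\item[(a)] alternating of degree $m\ge9$;
\item[(b)] classical of dimension $d\ge13$ over a field $\F_t$, where $t^d$ is polynomial;
\item[(c)] any other small group, in which case $|S|$ is polynomial.
\end{itemize}
Let $C(S)$ be the set of $3$-cycles, of long root elements, or of all elements, respectively. This is an $\Aut(S)$-invariant generating set of polynomial size. Its conjugation action presents $\Aut(S)$ as a permutation group of polynomial degree, and $|\Out(S)|$ is polynomial.

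Let $G$ be the universal cover of $S$, with one exception. If $S$ is alternating and its double cover has no faithful irreducible module of dimension at most $B$ by Wagner's bound, we take $G=S$. That bound says that such a module has dimension at least $2^{\lfloor(m-b-1)/2\rfloor}$, where $b$ is the number of ones in the binary expansion of $m$ \cite{Wag}. So the double cover is used only when $2^m$ is polynomial.

In each case $G$ is available as a matrix group of polynomial degree, with its map onto $S$ and with a center of polynomial order. For the spin groups and the double covers of alternating groups we use the Clifford algebra. The finitely many sporadic and exceptional covers are stored. By (A3), a representation of $G$ given on generators can be evaluated at any element.

\begin{prop}\label{SmallMod}
Let $S$ be small, and let $s$ be a prime with $\log s$ polynomial. We can compute all absolutely irreducible $G$-modules of dimension at most $B$ in characteristic $s$.
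\end{prop}
\begin{prf}
Choose a chain $G=G_0>G_1>\dots>G_l=1$ as follows. In case (a), take the inverse images of the alternating groups of degrees $m,m-1,\dots,5$. In case (b), take the inverse images of naturally embedded classical groups, lowering the dimension by at most $2$ at each step until it is at most $12$. In case (c) take $l=1$.

All indices in the chain are polynomial. Moreover, each $G_i$ has polynomially many absolutely irreducible modules of dimension at most $B$. In case (a) there are at most $B^{2.5}$ by \cite[Theorem 1.1(ii)]{GLT}. In case (b) we use that a simply connected group of rank $r$ over $\F_t$ has at most $27.2\,t^r$ conjugacy classes \cite[Theorem 1.1]{FG}.

Call an irreducible $\F_sG_i$-module \emph{admissible} if its absolutely irreducible constituents have dimension at most $B$. These constituents are pairwise non-isomorphic, so admissible modules have polynomial dimension. If $U$ is admissible for $G_i$, then any irreducible $G_{i+1}$-submodule $U'$ of $U$ is admissible, and $U$ is a quotient of the module induced from $U'$. We therefore obtain all admissible modules by going up the chain, inducing, taking composition factors, and discarding repetitions and inadmissible modules.
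\end{prf}

\begin{prop}\label{Actions}
Let $S$ be small. We can compute a list of transitive $S$-sets that includes every $S$-set of size at most $B$ on which an almost simple group with socle $S$ acts faithfully and primitively.
\end{prop}
\begin{prf}
A point stabilizer in $S$ of such an action is generated by four elements \cite[Theorem 2]{BLS}. If $S$ is of kind (c), or if $|S|\le B^9$, we try all quadruples.

Otherwise we use Liebeck's theorem \cite[Proposition 2]{Lie}. An almost simple primitive group of degree $m$ has order less than $m^9$, unless the action is one of the following.
\begin{itemize}
\item An alternating group acts on subsets, or on partitions into equal parts.
\item A classical group acts on an orbit of subspaces, or of pairs of subspaces of complementary dimensions. Here a symplectic group in characteristic $2$ may also be viewed as an orthogonal group.
\end{itemize}
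There are polynomially many primitive actions of these kinds, with explicit representatives; see \cite[\S4.1]{KL}. We enumerate each orbit, and abandon it if its length exceeds $B$.
\end{prf}

\subsection{Large groups}
Let $\bG$ be a simply connected simple algebraic group over $K$, and write $L(\lambda)$ for its irreducible module of highest weight $\lambda$.

\begin{prop}\label{Restricted}
We can compute all $\bG$ and all restricted $\lambda\ne0$ with $\dim L(\lambda)\le B$, together with the action of the root subgroups on $L(\lambda)$.
\end{prop}
\begin{prf}
The rank of $\bG$ and the coefficients of $\lambda$ are less than $B$. For one such $\lambda$ we construct the weight spaces $L_\mu$ of $L(\lambda)$ over $\F_p$, by induction on the height of $\lambda-\mu$. This height is polynomial. We stop if the total dimension exceeds $B$.

Let $e_i^{(a)},f_i^{(a)}$ be the divided powers belonging to the simple roots $\alpha_i$; see \cite[II.1.12]{Jan}. For $\mu\ne\lambda$, the space $L_\mu$ is spanned by the vectors $f_i^{(a)}w$ with $a\ge1$ and $w\in L_{\mu+a\alpha_i}$. A linear combination of these is zero if and only if it is killed by all $e_j^{(b)}$ with $b\ge1$. The commutation formulas express $e_j^{(b)}f_i^{(a)}w$ through maps between weight spaces already constructed. So linear algebra gives $L_\mu$ and the maps to and from it. The divided powers give the root subgroups for the roots $\pm\alpha_i$, and the others are conjugates of these.

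To list the weights, order the nodes of the Dynkin diagram so that all initial segments are connected. The restriction of $\lambda$ to a segment affords a section of $L(\lambda)$ for the corresponding Levi subgroup. Each segment has at most $B^{3.8}$ restricted irreducible modules of dimension at most $B$, by \cite[Theorem 1.1(i)]{GLT}. We therefore add one node at a time, trying at most $B$ coefficients for each weight retained.
\end{prf}

Propositions~\ref{SmallMod} and~\ref{Restricted}, with $q=p$, prove Theorem~\ref{Tables}.

Now let $S$ be large. Its universal cover is $G=\bG^\sigma$ for a Steinberg endomorphism $\sigma$. If $p=2$ we use type $C_r$ rather than $B_r$. The group $G$ is generated by polynomially many explicit root elements, on which the standard automorphisms act by known formulas. Again $|\Out(S)|$ is polynomial.

Call $p$ \emph{special} if $p=2$ and $\bG$ has type $C_r$ or $F_4$, or if $p=3$ and $\bG$ has type $G_2$. A non-trivial restricted module $L(\lambda)$ is \emph{basic} unless $p$ is special and the support of $\lambda$ contains simple roots of both lengths. The \emph{place} of a twisted basic module $L(\lambda)^{\varphi^i}$ is $i$, together with the length of the roots in the support if $p$ is special.

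By Steinberg's theorems \cite[\S\S7, 9, 11, 12]{St}, there is a finite set of places, depending on $\sigma$, with the following property. Every irreducible $KG$-module is, in a unique way, a tensor product of twisted basic modules in distinct places from this set. We call these its \emph{Steinberg factors}.

\begin{lem}\label{Factors}
If $W'\otimes W''$ is an irreducible $KG$-module, its set of Steinberg factors is the disjoint union of those of $W'$ and $W''$.
\end{lem}
\begin{prf}
It suffices to show that $L(\lambda)\otimes L(\mu)$ is reducible for basic modules in the same place. If a simple root $\alpha$ lies in both supports, the weight $\lambda+\mu-\alpha$ has multiplicity $2$, which is impossible in $L(\lambda+\mu)$. Otherwise $L(\lambda+\mu)$ is basic. By \cite[(1.6)]{Sei87}, a basic module is not a tensor product of two non-trivial restricted modules.
\end{prf}

Suppose that $S\le\PGL(V)$ is large and irreducible, with Steinberg factors $V_1,\dots,V_k$. By the lemma, the $\End(V_i)$ are precisely the minimal non-scalar $S$-invariant simple subalgebras of $M$. In particular they are permuted by $N_\fA(S)$.

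The number of irreducible $KG$-modules of dimension $n$ need not be polynomial, but most of them can be ignored. A \emph{cyclic product} is an irreducible module
$$W\otimes W^\tau\otimes\dots\otimes W^{\tau^{k-1}}\qquad(k\ge1),$$
where $W$ is a twisted basic module and $\tau$ is a type. Only polynomially many types act differently on $KG$-modules, so we can compute all cyclic products of dimension at most $B$. The following observation goes back to Seitz \cite{Sei88}; see also Schaffer \cite{Scha}.

\begin{lem}\label{Cyclic}
Assume Hypothesis~\ref{H} with $S$ large. If $N$ is maximal in $X$, then $V$ is a cyclic product.
\end{lem}
\begin{prf}
We may assume that there are $k\ge2$ Steinberg factors. Lemmas~\ref{Conn} and~\ref{TensGroup} give $S=O^{p'}(\bD^F)$. This group has a non-trivial direct factor for each orbit of $F$ on the $\End(V_i)$. So there is only one orbit. As $F$ centralizes $S$, we may take for $\tau$ the type of $F$.
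\end{prf}

The same proof applies when $X_0$ is replaced by any classical group in characteristic $p$ of dimension at least $13$.

For a large group we need a substitute for the set $C(S)$. Let $T\le\PGL(V)$ be large and irreducible, with a single Steinberg factor, and let $\rho:\bG\to\SL(V)$ be the corresponding representation. Write $\bT$ for the image of $\rho(\bG)$ in $\PGL(V)$. Write $\ft\subseteq M$ for the Lie algebra generated by the tangent spaces of the root subgroups of $\rho(\bG)$.

Each of these tangent spaces is spanned by the first non-zero coefficient of the matrix polynomial $\rho(x_\alpha(u))-1$ in $u$. Thus we can compute $\ft$. It is invariant under $\bT$ and depends only on $\bT$.

\begin{lem}\label{Lie}
{\rm (a)} The group $\bT$ depends only on the subgroup $T$, and it is normalized by $N_\fA(T)$.

{\rm (b)} If Hypothesis~\ref{H} holds and $S\le T<X_0$, then $X_0$ does not stabilize $\ft$.
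\end{lem}
\begin{prf}
(a) Let $\rho'$ be a second choice for $\rho$, or let it be $\rho$ followed by an element of $N_\fA(T)$. Every automorphism of $G$ extends to a bijective endomorphism of $\bG$, so we may assume that $\rho$ and $\rho'$ agree on $G$. Preceding either map by a positive or negative power of $\sigma$ changes neither its image nor its restriction to $G$. In this way both become twisted basic representations with places in Steinberg's set. They are then equivalent, and equal by Schur's lemma.

(b) If $V$ were a twisted natural module for $T$, Hypothesis~\ref{H} would give $T=X_0$. For all other modules of dimension $n\ge13$, the tables in \cite{Lue} give $\dim\bT\le3n$. Hence $\dim\ft\le3n$.

Suppose that $X_0$ stabilizes $\ft$, and let $W$ be a minimal $X_0$-submodule of $(\ft+K)/K$. It is non-trivial, because $X_0$ is perfect and irreducible. The non-trivial composition factors of $M=V\otimes V^*$ have dimension at least $n(n-1)/2-2>3n$, with one exception; see \cite[\S5.4]{KL}. The exception is the factor $V^\varphi$, for symplectic and orthogonal groups with $p=2$. So $W\cong V^\varphi$.

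The stabilizer $P$ in $X_0$ of a non-zero singular vector $v$ is perfect and fixes a non-zero vector of $W$. It therefore centralizes a non-scalar element of the inverse image of $W$ in $M$. The centralizer of $P$ in $M$ is spanned by $1$ and the map $x_v:w\mapsto(w,v)v$. Thus the inverse image, of dimension $n+1$, contains all $x_v$. But as $v$ runs through a totally singular subspace of dimension $n/2-1$, these span a space of dimension $n(n-2)/8>n+1$.
\end{prf}

\subsection{The list of candidates}
For a large group we use its root elements as generators. For a small group we choose two generators at random. This succeeds with probability bounded away from $0$ \cite{LSh}, and success can be verified by (A3).

\begin{lem}\label{Match}
Let $x_1,\dots,x_l$ be the chosen generators of a small or large irreducible subgroup of $\PGL(V)$, and let $y_1,\dots,y_l\in\PGL(V)$. There is at most one $g\in\PGL(V)$ with $y_i^g=x_i$ for all $i$. We can decide whether it exists, and compute it.
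\end{lem}
\begin{prf}
Uniqueness was noted in Subsection~\ref{Not}. Once suitable lifts to $\GL(V)$ are chosen, the problem is linear. In the small case, comparison of determinants leaves at most $n^2$ choices. In the large case the $x_i$ are unipotent, and we take unipotent lifts.
\end{prf}

In this situation we say that $(y_i)$ \emph{matches} $(x_i)$.

\begin{prop}\label{Cand}
We can compute a list of subgroups $S$ satisfying Hypothesis~\ref{H}, with generators for $\hat N$. Each maximal subgroup of $X$ in class $\cS$ is conjugate in $X$ to $N_X(S)$ for exactly one member $S$ of the list.
\end{prop}
\begin{prf}
Take all irreducible modules of dimension $n$ for the small groups, and all cyclic products of dimension $n$ for the large groups. For each, compute the field of definition and the invariant forms. Retain those for which these define $X_0$ and $S\ne X_0$, and conjugate them into $X_0$. By Lemma~\ref{Cyclic}, the socle of every maximal subgroup in $\cS$ is $\Gamma$-conjugate to one of the groups obtained.

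Let $S,S'$ be two of them, and suppose that they are isomorphic. Apply Lemma~\ref{Match} for each isomorphism $S\to S'$ modulo inner automorphisms and each type modulo the type of $F$. This finds all elements of $\fA$ conjugating $S$ to $S'$, modulo $S\Gamma_0$. They lie in $\Gamma$, since $S$ determines $X_0$. So we can remove repetitions and compute $N_\Gamma(S)$.

Let $O$ be the image of $N_\Gamma(S)$ in $\Out(X_0)$. The $X_0$-classes of $\Gamma$-conjugates $S^a$ correspond to the cosets $Oa$. The condition $X=X_0N_X(S^a)$ says that $X/X_0$ fixes the coset, and distinct fixed cosets give groups that are not conjugate in $X$. We list these cosets by (A4). For each we select the elements of $N_\Gamma(S)^a/S^a\Gamma_0$ whose images lie in $X/X_0$.
\end{prf}

\section{Reduction to minimal overgroups}\label{Red}

In this section and the next two, $S$ is a member of the list of Proposition~\ref{Cand}. If $q=2$ and $|S|\le6048$, then $|X|$ is bounded and maximality can be decided by exhaustive search. We exclude this case, so that Lemma~\ref{Conn} applies.

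\begin{thm}\label{Crit}
The group $N$ fails to be maximal in $X$ if and only if one of the following holds.

{\rm (1)} There is a decomposition $V=W_1\oplus\dots\oplus W_m$ into $m\ge2$ non-zero subspaces whose projections are fixed by $\Gamma_0$ and permuted primitively by $N$.

{\rm (2)} The group $\hat N$ stabilizes a tensor decomposition, and is transitive on its members or on all but one of them. The group $\bD$ of Lemma~\ref{TensGroup} satisfies $|S|_p<q^{\nu(\bD)}$.

{\rm (3)} The group $N$ normalizes an elementary abelian subgroup $E<X_0$ of order $n^2$. The group $E$ is irreducible on $V$, and $N$ is irreducible on $E$.

{\rm (4)} The group $N$ normalizes a simple group $T$ with $S<T<X_0$, and $TN$ is almost simple with maximal subgroup $N$. If $T$ is large, then $V$ has a single Steinberg factor for $T$.
\end{thm}
\begin{prf}
By Lemmas~\ref{Normalize} and~\ref{Conn}, each of (2), (3) and (4) implies that $N$ is not maximal.

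Assume (1). Invariance under $\Gamma_0$ means that the $W_i$ are defined over $\F$, and are mutually orthogonal if there is a form. The irreducible group $S$ is transitive on them, so $m\ge5$. Let $D$ be the subgroup of $X_0$ fixing every $W_i$.

If $X_0=\SL_n(2)$, then $\dim W_1>1$, since a group of permutation matrices is reducible. In all cases, therefore, there is an isometry $g\ne1$ over $\F$ that fixes $W_1$ and is trivial on the other summands. If $x\in S$ moves $W_1$, then $[g,x]$ is a non-trivial element of $D$. As $D$ is normalized by $N$ and does not contain $S$, we have $D\not\le N$. Lemma~\ref{Normalize} applies.

Conversely, suppose that $N$ is not maximal, and choose $Y<X$ containing $N$ as a maximal subgroup. Let $D\le Y\cap X_0$ be a minimal normal subgroup of $Y$. Since $Y$ does not normalize $S$, we have $D\not\le N$, and so $Y=DN$. Also $D\ne X_0$.

We first make an observation. \emph{If $\hat Y$ stabilizes a tensor decomposition and $D$ normalizes each member, then {\rm (2)} holds.} Indeed, $\hat N$ and $\hat Y$ have the same orbits on the members. Keep one orbit, and replace any remaining members by their product. The resulting group $O^{p'}(\bD^F)$ is normalized by $Y$, so it is not $S$. Now apply Lemma~\ref{Conn}.

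Let $A\subseteq M$ be the span of the inverse image of $D$ in $\GL(V)$. This algebra is $\hat Y$-invariant, and it is semisimple by Clifford's theorem.

Suppose that $A$ is not simple. Then $S$ is transitive on its primitive central idempotents. The abelian group $\Gamma_0$ is not, since otherwise its centralizer $S$ would induce an abelian group on them. The sums over the $\Gamma_0$-orbits form an $N$-invariant set of at least two projections. Passing to a maximal system of blocks gives (1).

If $A$ is simple and $A\ne M$, the observation applies to $A$ and its centralizer. So assume that $A=M$.

If $D$ is abelian, the commutator pairing $D\times D\to K^\times$ is non-degenerate by Schur's lemma. Hence lifts of distinct elements of $D$ are linearly independent, $|D|=n^2$, and (3) holds.

Otherwise $D=T_1\times\dots\times T_k$ with $T_i$ non-abelian simple. The inverse images of the $T_i$ commute by the three subgroups lemma. If $k\ge2$, their spans form a tensor decomposition, and the observation applies.

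Finally let $D=T$ be simple. Then $S\le T$, because $\Out(T)$ is solvable and $C_{\PGL(V)}(T)=1$. It follows that $C_Y(T)\le C_X(S)=1$, so $Y$ is almost simple. If $T$ is large and has several Steinberg factors on $V$, the observation applies to these. Otherwise (4) holds.
\end{prf}

\section{Overgroups which preserve a structure on $V$}\label{Geo}

We consider conditions (1), (2) and (3) of Theorem~\ref{Crit} in turn.

\subsection{The imprimitive case}

\begin{lem}\label{Test1}
We can decide whether {\rm (1)} holds.
\end{lem}
\begin{prf}
If it does, then $\mu(S)\le m\le n$. So $S$ is small, and its action on the summands occurs in the list of Proposition~\ref{Actions}.

Take a member of this list of degree $m>1$ dividing $n$, and let $G_1<G$ be a point stabilizer. If $W$ is a $KG_1$-submodule of $V$ of dimension $n/m$, its translates span $V$, so $V$ is induced from $W$. Then $W$ is irreducible, and
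$$\Hom_{KG_1}(W,V)\cong\End_{KG}(V)=K.$$
Thus $W$ is determined by its isomorphism type, and (A2) yields all possibilities for $W$. For each we form the projections onto its translates and apply the generators of $\hat N$ and of $\Gamma_0$.
\end{prf}

For groups of Lie type in non-defining characteristic, Theorem 6.1 of \cite{HHM} shows that a maximal block stabilizer is parabolic, apart from finitely many groups. This would shorten the search, but it is not needed for a polynomial bound.

\subsection{The tensor product case}

\begin{lem}\label{Test2}
We can decide whether {\rm (2)} holds.
\end{lem}
\begin{prf}
Let $\mathcal A$ be the set of $S$-invariant unital simple subalgebras of $M$ other than $K$ and $M$. Each arises from an isomorphism $V\cong W'\otimes W''$ of $KG$-modules. Such an isomorphism is unique up to a scalar, so the subalgebra is determined by the isomorphism types of $W'$ and $W''$.

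If $S$ is small, we compute $\mathcal A$ by trying all pairs from Proposition~\ref{SmallMod}. If $S$ is large, Lemma~\ref{Factors} shows that the members of $\mathcal A$ correspond to sets of Steinberg factors, and there are at most $n$ such sets. In both cases $|\mathcal A|$ is polynomial.

Now compute the orbits of $\hat N$ on $\mathcal A$. For each orbit whose members commute, adjoin the centralizer of their product if this is not $K$. Then compare $q^{\nu(\bD)}$ with $|S|_p$. By Lemma~\ref{TensInd}, every decomposition as in (2) is examined.
\end{prf}

\subsection{The extraspecial case}

\begin{lem}\label{Test3}
We can decide whether {\rm (3)} holds.
\end{lem}
\begin{prf}
If it does, then $n=s^k$ for a prime $s\ne p$. The group $S$ acts faithfully on the $n^2$ elements of $E$, so it is small.

Let $E_0\le\PGL(V)$ be the image of an extraspecial group of order $s^{1+2k}$ in a faithful irreducible representation. Every isomorphism $E\to E_0$ that preserves the commutator pairing is induced by an element of $\PGL(V)$. In particular, the normalizer of $E_0$ has the form $E_0.\Sp_{2k}(s)$; see \cite[\S4.6]{KL}.

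The group $E$ is an irreducible $\F_sN$-module of dimension $2k$, and $N$ preserves the pairing up to a character $\chi:N\to\F_s^\times$. We list all irreducible $\F_sN$-modules $E'$ of this dimension by inducing from $S$ and using Proposition~\ref{SmallMod}. There are at most $|N:S|$ characters $\chi$, and each space $\Hom_N(E',{E'}^*\otimes\chi)$ has at most $n^2$ elements. So we can list all possible pairings. Choosing symplectic bases, we obtain polynomially many homomorphisms $S\to\Sp_{2k}(s)$. Up to conjugacy, one of them is the action on $E$.

An element of $\Sp_{2k}(s)$ has $n^2$ lifts to the normalizer of $E_0$, and we find them by solving linear equations. For each homomorphism we try all $n^4$ pairs of lifts of the images of the two generators of $S$. Whenever a pair matches these generators by an element $g$, we obtain a group $E_0^g$. Every $E$ as in (3) arises in this way. It remains to list the elements of $E_0^g$ and check the conditions in (3).
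\end{prf}

\section{Almost simple overgroups}\label{AS}

Here we treat condition (4) of Theorem~\ref{Crit}. We describe a test which succeeds whenever (4) holds, and which succeeds only if $N$ is not maximal.

\subsection{Outline of the method}\label{Outline}
We run through the isomorphism types of small and large groups $T$ with $|S|<|T|<|X_0|$. Call an embedding $S\to T$ \emph{relevant} if it extends to an embedding of $N$ as a maximal subgroup of an almost simple group with socle $T$.

\begin{lem}\label{Reduce}
Suppose that we can compute a list of tuples in $T$ which contains, up to $\Aut(T)$, the image of the generators of $S$ under every relevant embedding. Then the required test exists for overgroups isomorphic to $T$, provided that $T$ is small or classical.
\end{lem}
\begin{prf}
If $T$ is small, let $\rho$ run through its irreducible projective representations of degree $n$. If $T$ is large, let $\rho$ run through its twisted basic representations of degree $n$. Both lists are invariant under $\Aut(T)$. We can evaluate $\rho$ on each tuple. For small $T$ we use (A3), and for large classical $T$ we use Gaussian elimination to write a matrix as a product of root elements.

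Whenever the image of a tuple matches the generators of $S$ by an element $g$, put $T_1=\rho(T)^g$. Then $S<T_1$. By the uniqueness in Lemma~\ref{Match}, every group as in (4) that is isomorphic to $T$ occurs as some $T_1$. We check on generators whether $T_1\le X_0$, and discard $T_1$ if not.

For small $T$, the test succeeds if $\hat N$ stabilizes the set $C(T_1)$. This holds exactly when $N$ normalizes $T_1$, and then Lemma~\ref{Normalize} applies.

For large $T$, the test succeeds if the Lie algebra $\ft$ of $T_1$ is stabilized by $\hat N$ but not by $X_0$. By Lemma~\ref{Lie}, this holds for a group as in (4). Conversely, if it holds, the stabilizer of $\ft$ is a proper subgroup of $X$ containing $N$ and $T_1$. As $T_1\not\le N$, the group $N$ is not maximal.
\end{prf}

If $T$ is small, then so is $S$. If $T$ is small of kind (c), we can take the list of all pairs of elements of $T$. Three cases remain.

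\subsection{The case $T$ is alternating}
Let $T$ have degree $m\ge9$, so that $m\le B$. A transitive imprimitive maximal subgroup of an alternating or symmetric group of degree $m$ is not almost simple. An intransitive one is almost simple only if it has an orbit of length at most $2$.

In a relevant embedding, therefore, $S$ has at most two fixed points, and its action on the other points occurs in the list of Proposition~\ref{Actions}. This provides the list required in Lemma~\ref{Reduce}.

\subsection{The case $T$ is classical of dimension at least $13$}
Here $T$ may be small or large. Let $U$ be its natural module, of dimension $d\le B$ over a field $\F'$. An embedding $S\to T$ makes $U$ a module for the universal cover of $S$.

\begin{lem}\label{Shape}
For a relevant embedding, one of the following holds.

{\rm (i)} We have $U=U_1\oplus U_0$, where $U_1$ is non-trivial irreducible and $U_0$ is trivial of dimension at most $2$.

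{\rm (ii)} The module $U$ is the direct sum of two totally singular irreducible submodules $U_1$ and $U_2$.

{\rm (iii)} The group $T$ is orthogonal in characteristic $2$, and $S$ is the stabilizer of a non-singular vector $v$. We put $U_1=v^\perp/\langle v\rangle$.

If $S$ is large, the absolutely irreducible constituents of $U_1$ are cyclic products.
\end{lem}
\begin{prf}
Apply Aschbacher's theorem \cite[Theorem 1.2.1]{KL} to the maximal subgroup $N$ of $TN$. If $N$ is in class $\cS$, then $U$ is absolutely irreducible, and the last assertion is Lemma~\ref{Cyclic}.

Otherwise $N$ is an almost simple geometric maximal subgroup, and we read off the possibilities from \cite[Chapter 4]{KL}. Parabolic subgroups, the maximal wreath products in $\mathcal C_2$, and the members of $\mathcal C_4$, $\mathcal C_6$ and $\mathcal C_7$ are not almost simple. Neither is a group with a non-trivial normal classical subgroup on each of two complementary summands.

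What remains of $\mathcal C_1$ gives (i) or (iii). What remains of $\mathcal C_2$ is the type $\GL_{d/2}.2$, which gives (ii). In $\mathcal C_3$, $\mathcal C_5$ and $\mathcal C_8$, the socle is a classical group acting irreducibly on $U$.

In all the geometric cases, the constituents of $U_1$ are twists of a natural module for $S$. This is a basic module, except for $\Omega_4^-$, where it is a cyclic product with two factors.
\end{prf}

By Section~\ref{Mod} and (A2), we can list all possibilities for the $\F'$-module $U_1$. If $T$ is linear, this gives the embeddings up to conjugacy in $\GL(U)$. Otherwise we must also list the invariant forms up to isometries commuting with $S$.

In case (i), the summands are orthogonal, and there are at most two classes of forms on $U_0$. Linear algebra gives a non-zero invariant form $b$ of the required kind on $U_1$, if there is one. Its adjoint induces an automorphism $z\mapsto\bar z$ of order at most $2$ of the field $\End_S(U_1)$. The other such forms are $b(xz,y)$ with $0\ne z=\bar z$, and the class depends only on $z$ modulo the elements $w\bar w$. So there are at most two classes, and we obtain representatives from a non-square of this field. In characteristic $2$, an invariant quadratic form on $U_1$ is determined by its polar form, and its existence is a linear condition.

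In case (ii), the space $U$ is the hyperbolic space on $U_1$, and is determined by $U_1$.

In case (iii), we identify the symplectic space $U_1$ with $v^\perp/\langle v\rangle$ for a fixed $v$. We then invert the isomorphism from the stabilizer of $v$ onto $\Sp(v^\perp/\langle v\rangle)$. Explicitly, a symplectic map lifts uniquely to an isometry of $v^\perp$, and exactly one of the two extensions of this isometry to $U$ lies in $T$.

Finally we discard the forms that are not similar to the form defining $T$, and transform the others into it. This gives the list required in Lemma~\ref{Reduce}.

\subsection{The remaining case}
Now $T$ is large, and is exceptional or classical of dimension at most $12$. Let $\bG$ be its simply connected algebraic group, so that $\dim\bG\le248$. We search for the algebraic group $\bT$ instead of $T$.

\begin{lem}\label{Elim}
Let $\rho$ be a basic representation of $\bG$ of degree $n$. We can compute all conjugates of the image of $\rho(\bG)$ in $\PGL(V)$ that contain $S$.
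\end{lem}
\begin{prf}
Let $\pi=\rho$ if $p<250$, and let $\pi$ be the adjoint representation otherwise. In the first case there are only finitely many restricted weights. So in both cases the degree $b$ of $\pi$ and its weights are bounded. Let $\mathbf H\le\PGL_b(K)$ be the image of $\pi$. Every element of $\bG$ is a product of a fixed bounded sequence of root elements, so (A5) gives equations of bounded degree for $\mathbf H$.

A conjugate as in the statement gives an embedding $\iota:S\to\mathbf H$, and hence a projective representation $\theta$ of $S$ of degree $b$. As $S$ is irreducible on $V$, the group $\iota(S)$ lies in no proper parabolic subgroup of $\mathbf H$.

We can list the possibilities for $\theta$ up to equivalence. If $p<250$, it is the given representation on $V$. Otherwise it is a linear representation of degree at most $p-2$. Such a representation of a group with no non-trivial normal $p$-subgroup is completely reducible \cite[Theorem A]{Gur}. It has at most $248$ summands. These are listed in Proposition~\ref{SmallMod} if $S$ is small, and each has at most seven Steinberg factors if $S$ is large.

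For each $\theta$ consider the variety
$$Z_\theta=\{g\in\GL_b(K)\mid\theta(S)^g\le\mathbf H\}.$$
It is defined by equations of bounded degree, obtained from the generators of $S$. By (A5) we compute a point on each irreducible component.

Let $I\subseteq\Hom(S,\mathbf H)$ consist of the homomorphisms whose image lies in no proper parabolic subgroup. This set is open, since flag varieties are complete. It is a finite union of $\mathbf H$-orbits \cite[Theorem 1.2]{Mar}, each of which is closed \cite[Proposition 2.16, Theorem 3.1]{BMR}. So the orbit of $\iota$ is open and closed, and its inverse image in the appropriate $Z_\theta$ is a non-empty union of components. One of our points therefore gives an $\mathbf H$-conjugate of $\iota$.

For each point, use (A5) to write the images of the generators of $S$ as products of root elements. Then apply $\rho$ and use Lemma~\ref{Match}. This produces all the conjugates sought.
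\end{prf}

Let $\bT$ run through the groups given by the lemma, and let $\ft$ be the corresponding Lie algebra. The test succeeds if, for some $\bT$,
\begin{equation}\label{Cert}
\bT\le\bX,\qquad |S|_p<q^{\nu(\bT)},\qquad\text{and $\ft$ is stabilized by $\hat N$ but not by $X_0$.}
\end{equation}
The first condition is checked on root subgroups.

Suppose that (\ref{Cert}) holds. The connected stabilizer $\bD$ of $\ft$ in $\bX$ is $\hat N$-invariant, and it contains $\bT$ but not $X_0$. As $\nu(\bD)\ge\nu(\bT)$, Lemma~\ref{Conn} shows that $N$ is not maximal.

Conversely, let $T$ be as in (4). Its algebraic group $\bT$ is among those computed, and Lemma~\ref{Lie} gives the last condition in (\ref{Cert}).

We claim that $\bT\le\bX$. If $V$ is self-dual for $T$, it is self-dual for $\bG$ by Steinberg's theorems, and the invariant bilinear forms agree. It remains to consider a quadratic form when $p=2$. There are then only finitely many pairs $(\bG,\rho)$. The stabilizers of the quadratic forms not fixed by $\bG$ constitute a constructible family of proper subgroups. By \cite[Proposition 3.5]{LP}, no member of such a family contains $T$ once $|T|$ exceeds a constant. As $T$ is large, the claim follows.

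Finally, $\bT$ is $\hat N$-invariant and $S<T\le O^{p'}(\bT^F)$. So Lemma~\ref{Conn} gives the inequality in (\ref{Cert}).

\medskip
The cases above together prove the following.

\begin{prop}\label{Test4}
There is a test, running in Las Vegas polynomial time, which succeeds if condition {\rm (4)} of Theorem~\ref{Crit} holds and does not succeed if $N$ is maximal in $X$.
\end{prop}

\section{The proof of the main theorem}\label{End}

Compute the list of Proposition~\ref{Cand}; it has polynomial length. If a member $S$ is one of those excluded at the beginning of Section~\ref{Red}, decide its maximality by exhaustive search. To every other member apply Lemmas~\ref{Test1}, \ref{Test2} and~\ref{Test3}, and Proposition~\ref{Test4}.

By Theorem~\ref{Crit}, the group $N_X(S)$ is maximal if and only if conditions (1), (2) and (3) all fail and the test of Proposition~\ref{Test4} does not succeed. We output these groups. By Proposition~\ref{Cand}, each conjugacy class of maximal subgroups of $X$ in class $\cS$ is represented exactly once. This proves Theorem~\ref{Main}.\hfill$\diamond$

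\end{document}
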